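# Integration by parts and Pohozaev identities for fractional-order operators on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be an $x$-dependent pseudodifferential operator or system of order $2a>0$ with even, positive definite principal symbol, and let $\Omega$ be a bounded Lipschitz domain. For solutions $u$ of the homogeneous Dirichlet problem we show that $d^{-a}u$, $d(x)=\operatorname{dist}(x,\partial\Omega)$, has a boundary value in $L_2(\partial\Omega)$. The integration-by-parts formula and the Pohozaev identity, shown by Grubb for smooth domains, remain valid. This is new even for $(-\Delta)^a$, $0<a<1$. For complex principal symbols we prove the formula on $C^1$-domains, and show that it can fail on a square.

## 1. Introduction

The model for the operators in this paper is the fractional Laplacian $(-\Delta)^a=\operatorname{Op}(|\xi|^{2a})$ on $\mathbb R^n$, $n\ge2$. More generally, let $P$ be an elliptic pseudodifferential operator ($\psi$do) of order $2a$ whose principal symbol $p_0(x,\xi)$ is even in $\xi$. On a smooth domain, the solutions of
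$$r^+Pu=f\ \text{ in }\Omega,\qquad \operatorname{supp}u\subset\overline\Omega, \tag{1.1}$$
behave like $d^a$. The boundary value $\gamma_0(d^{-a}u)$ then takes the place of the normal derivative.

The Pohozaev identity containing this boundary value is due to Ros-Oton and Serra [RS14], for $(-\Delta)^a$ on $C^{1,1}$-domains. It was extended to $a>1$ in [RS15], to symmetric stable operators in [RSV17], and to general vector fields in [DFW21]. Grubb [G16] obtained it for $x$-dependent $\psi$do's with even symbol, for $0<a<1$ and $C^\infty$-domains; see also [G18, G22]. Dipierro, Ros-Oton, Serra and Valdinoci [DRSV22] reached $C^{1,\alpha}$-domains for translation-invariant stable operators. These proofs rest on regularity of the weighted quotient up to the boundary, which is lost at a corner.

For differential operators, Rellich identities are basic in the theory on Lipschitz domains, cf. [JK81, PV95]. Less is known for fractional orders. Borthagaray and Nochetto [BN23] proved sharp Besov regularity. The closest result to ours is that of Colombo, Fernández-Real and Ros-Oton [CFR26], applied further in [MY26]. For symmetric stable operators comparable to $(-\Delta)^a$, $0<a<1$, they bound $d^{-a}u$ in $L_2$ uniformly on the level sets of $d$. They use the Pohozaev identity on smooth approximating domains, and point to the lack of a trace as the obstacle to working on $\partial\Omega$ itself.

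In the present paper we construct the trace and prove the identity. Let $a>0$, and let $P$ be an $N\times N$-system of order $2a$ with even principal symbol $p_0$. The terms of order $2a-1$ are arbitrary. Assume one of the following, for $x\in\overline\Omega$, $\xi\neq0$:

- **(H1)** $\Omega$ is a bounded Lipschitz domain, and $p_0$ is Hermitian positive definite.
- **(H2)** $\Omega$ is a bounded $C^1$-domain, and either $p_0+p_0^*$ is positive definite, or $N=1$ and $p_0$ avoids a closed ray from $0$.

Our main results are as follows. Let $u,u'\in\dot H^a(\overline\Omega)$ with $r^+Pu,\ r^+P^*u'\in\overline H^{\frac12-a+\varepsilon}(\Omega)$, $\varepsilon>0$. Then $\gamma_0(d^{-a}u)$ and $\gamma_0(d^{-a}u')$ exist almost everywhere and belong to $L_2(\partial\Omega)$, and
$$
\begin{aligned}
\langle r^+Pu,\partial_ju'\rangle+\langle\partial_ju,r^+P^*u'\rangle
={}&\Gamma(a+1)^2\int_{\partial\Omega}\nu_j\,\big(s_0\gamma_0(d^{-a}u),\gamma_0(d^{-a}u')\big)\,d\sigma\\
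&+\langle[P,\partial_j]u,u'\rangle .
\end{aligned}\tag{1.2}
$$
Here $\nu$ is the interior normal, $s_0(x)=p_0(x,\nu(x))$, and $(\cdot,\cdot)$ is the scalar product in $\mathbb C^N$. The statement $\gamma_0v(y)=w$ means that the average of $|v-w|^2$ over $B(y,r)\cap\Omega$ tends to $0$ as $r\to0$. The Pohozaev identity on Lipschitz domains is a corollary.

Case (H2) contains [G16, Th. 4.5] for $n\ge2$, with the same class of data. The natural common strengthening of (H1) and (H2) is false: for every $a>0$ there is a strongly elliptic even symbol for which the boundary integral in (1.2) diverges on a square (Theorem 4.5). Our symbols are smooth for $\xi\ne0$, so the rough kernels in [RSV17, CFR26] and the noneven kernels in [DRSV22] are not covered.

No maximum principle is available in this generality. We reduce (1.1) to an equation of order $0$, using a variant of the order-reducing operators of [G15] with kernels supported in a cone. A second-order version of Savaré's difference quotient method [Sa98] shows that the solution of the reduced equation is in $H^{1/2}$ at frequencies outside a cone containing the normals. Inside that cone, an even symbol can be approximated by symbols of support-preserving operators. The error is absorbed by an estimate for even singular integrals acting across the boundary.

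That estimate uses several known ideas: the half-space cancellation of even kernels [MOV09, CT12], Dorronsoro's affine approximation [D85], and integration by parts in the Dahlberg–Kenig–Stein coordinates, as in [KP01].

*Plan of the paper:* Standard facts are collected in the Appendix. Section 2 treats even operators and order-reducing operators relative to a Lipschitz graph. Section 3 proves (1.2) above a graph. Section 4 deals with bounded domains, the Pohozaev identity and the counterexample.

## 2. Even operators across a Lipschitz graph

### 2.1 Some notation

Fix $M\ge1$, and let $\psi\colon\mathbb R^{n-1}\to\mathbb R$ have Lipschitz constant $L\le M$. Set
$$\delta(x)=x_n-\psi(x'),\qquad \Omega_\pm=\{\pm\delta>0\},\qquad\Sigma=\{\delta=0\}.$$
For $z\in\mathbb R^{n-1}$, let $z_\Sigma=(z,\psi(z))$ and $B_\pm(z,r)=B(z_\Sigma,r)\cap\Omega_\pm$. Restriction to $\Omega_\pm$ is denoted $r^\pm$. Extension by zero is denoted $e^\pm$ and is often left out. The translation $\tau_yv=v(\cdot-y)$ preserves support in $\overline\Omega_+$ when $y$ lies in the cone $\mathcal C_M=\{y_n\ge M|y'|\}$.

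We write $\|\cdot\|$ for $L_2$-norms and $\|\cdot\|_{1/2}$ for $H^{1/2}$-norms, and let $\mathcal T=L_2(\mathbb R^{n-1}\times\mathbb R_+,\,dz\,dr/r)$. For functions $\phi$ on $\mathbb R^{n-1}$ used as kernels, $\phi_r=r^{1-n}\phi(\cdot/r)$. In this section the constants in $\lesssim$ depend only on $n,N,M,a$.

### 2.2 A space of functions with boundary values

For $W\in L_2(\Omega_\pm)$, let $W_{z,r}$ be the average over $B_\pm(z,r)$, and set
$$\omega_W(z,r)=\big(\operatorname{avg}_{B_\pm(z,r)}|W-W_{z,r}|^2\big)^{1/2},\qquad W^*(z)=\sup_{r>0}\big(\operatorname{avg}_{B_\pm(z,r)}|W|^2\big)^{1/2}.$$
Since $\omega_W^2\lesssim r^{-2n}\iint_{B_\pm\times B_\pm}|W(x)-W(y)|^2\,dx\,dy$, Fubini's theorem gives
$$\|r^{-\kappa}\omega_W\|_{\mathcal T}\lesssim\|W\|_{\overline H^{1/2+\kappa}(\Omega_\pm)},\qquad0\le\kappa<\tfrac12. \tag{2.1}$$

Let $\mathcal X_\pm$ consist of the $W\in\overline H^{1/2}(\Omega_\pm)$ such that $W^*\in L_2$ and $\gamma_0W$ exists a.e. on $\Sigma$. It is a Banach space with the norm $\|W\|_{\mathcal X}=\|W\|_{1/2}+\|W^*\|$; the existence of $\gamma_0W$ passes to limits because the maximal function is part of the norm.

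**Lemma 2.1.** *$1^\circ$ Let $W\in\overline H^{1/2}(\Omega_\pm)$ and $m(z,r)=\int Wk_{z,r}\,dx$ for $0<r\le1$, where the $k_{z,r}$ are probability densities bounded by $Cr^{-n}$ and supported in $B_\pm(z,Cr)$. Then*
$$\|W^*\|\lesssim\|W\|_{1/2}+\|\sup\nolimits_r|m|\|.$$
*If this is finite and $m$ converges a.e. as $r\to0$, then $W\in\mathcal X_\pm$.*

*$2^\circ$ $\overline H^s(\Omega_\pm)\subset\mathcal X_\pm$ for $s>\frac12$.*

*$3^\circ$ Multiplication by $b(x)$ has norm $\lesssim\|b\|_\infty+(\|b\|_\infty\|\nabla b\|_\infty)^{1/2}$ in $\mathcal X_\pm$.*

*$4^\circ$ Let $\Pi$ be the Fourier projection onto $\{|\xi'|\ge2M|\xi_n|\}$. If $F=\Pi F\in H^{1/2}(\mathbb R^n)$, then $r^\pm F\in\mathcal X_\pm$, with norm $\lesssim\|F\|_{1/2}$.*

*Proof.* $1^\circ$. We have $\omega_W(z,r)^2\lesssim\int_r^{2r}\omega_W(z,\rho)^2\,d\rho/\rho$. By (2.1), $\|\sup_r\omega_W\|\lesssim\|W\|_{1/2}$, and $\omega_W\to0$ a.e. as $r\to0$. Moreover, $|m(z,r)-W_{z,Cr}|\lesssim\omega_W(z,Cr)$. This handles small radii. The radii $\ge1$ contribute to $\|W^*\|^2$ at most a constant times
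$$\sum_{j\ge0}2^{-jn}\int\!\!\int_{B_\pm(z,2^j)}|W|^2\,dx\,dz\lesssim\|W\|^2.$$

$2^\circ$. The sum $\sum_{j\ge0}|W_{z,2^{-j}}-W_{z,2^{-j-1}}|$ is $\lesssim\int_0^2\omega_W\,dr/r$. This is in $L_2$ by (2.1) with a small $\kappa>0$. Now apply $1^\circ$.

$3^\circ$. Use that $\int|b(x)-b(y)|^2|x-y|^{-n-1}dy\lesssim\|b\|_\infty\|\nabla b\|_\infty$.

$4^\circ$. We decompose $F$ into functions constant along lines transversal to $\Sigma$. (For the related link between conical Fourier energy and projections, see [ChT20].) By density and completeness we can assume that $\hat F$ is bounded with compact support. Then $F$ is continuous.

Let $\Theta=\{\theta'\in\mathbb R^{n-1}:|\theta'|\le\frac2{3M}\}$. The image of Lebesgue measure on $\Theta$ under $\theta'\mapsto-\theta'\cdot\xi'$ is $|\xi'|^{-1}k(\xi_n/|\xi'|)\,d\xi_n$, where $k\gtrsim1$ on $[-\frac1{2M},\frac1{2M}]$. Define functions on $\mathbb R^{n-1}$ by
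$$\hat F_{\theta'}(\xi')=\frac{|\xi'|\,\hat F(\xi',-\theta'\cdot\xi')}{2\pi\,k(-\theta'\cdot\xi'/|\xi'|)}.$$
Then
$$F(x)=\int_\Theta F_{\theta'}(x'-x_n\theta')\,d\theta',\qquad\int_\Theta\|F_{\theta'}\|^2\,d\theta'\lesssim\|F\|_{1/2}^2.$$
With $\mathcal M$ denoting the Hardy–Littlewood maximal operator, it follows that
$$\sup_r|F_{z,r}|\lesssim\int_\Theta(\mathcal MF_{\theta'})(z-\psi(z)\theta')\,d\theta'.$$
The maps $z\mapsto z-\psi(z)\theta'$ are uniformly bi-Lipschitz, so $1^\circ$ applies. ∎

### 2.3 The basic estimate

Fix a radial function $\varphi\ge0$ in $C_0^\infty(\{|z|<1\})$ with integral $1$. Set $\psi^r=\varphi_r*\psi$ and
$$\beta(z,r)=\int_{\mathbb R^{n-1}}\frac{|\psi(z+ry)-\psi^r(z)-ry\cdot\nabla\psi^r(z)|}{r}\,\frac{dy}{(1+|y|)^{n+1}}.$$
Convolution with $\varphi_r$ reproduces affine functions, so
$$r\big(|\nabla^2\psi^r|+|\nabla\partial_r\psi^r|+|\partial_r^2\psi^r|\big)\lesssim\beta\lesssim L. \tag{2.2}$$
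The next lemma is a form of Dorronsoro's estimate.

**Lemma 2.2.** *$\|\beta F\|_{\mathcal T}\lesssim L\,\|\mathcal NF\|$, where $\mathcal NF(z)=\sup_{|z'-z|<r}|F(z',r)|$.*

*Proof.* We have
$$|\zeta|^{-1}\big|e^{iy\cdot\zeta}-\hat\varphi(\zeta)(1+iy\cdot\zeta)\big|\lesssim\langle y\rangle\min\{\langle y\rangle|\zeta|,1,|\zeta|^{-1}\}.$$
By Plancherel's theorem, the first fraction in the definition of $\beta$ therefore has $\mathcal T$-norm $\lesssim\langle y\rangle\log^{1/2}(2+|y|)\|\nabla\psi\|$. Hence $\|\beta\|_{\mathcal T}\lesssim\|\nabla\psi\|$ when $\psi$ has compact support.

Given a ball $B(z_0,R)$, write $\psi=\psi_1+\psi_2$ with Lipschitz constants $\lesssim L$, where $\psi_1$ is supported in $B(z_0,4R)$ and $\psi_2$ is constant on $B(z_0,3R)$. On $B(z_0,R)\times\,]0,R[$, the contribution of $\psi_2$ to $\beta$ is $\lesssim Lr/R$. Thus $\beta^2\,dz\,dr/r$ is a Carleson measure with constant $\lesssim L^2$, and Carleson's lemma [St93, Ch. II] gives the claim. ∎

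For a symbol $c$ homogeneous of degree $0$, set
$$T_c^\pm=r^\pm\operatorname{Op}(c)e^\mp.$$
Let $|c|_k$ be the norm in $C^k(S^{n-1})$, where $k=k(n)$ is fixed and sufficiently large.

**Theorem 2.3.** *Let $c(\xi)$ be smooth, even and homogeneous of degree $0$. Then $T_c^\pm$ maps $\mathcal X_\mp$ into $\mathcal X_\pm$, and*
$$\|T_c^\pm W\|_{\mathcal X}\lesssim|c|_k\big(\|W\|_{1/2}+L\|W^*\|\big). \tag{2.3}$$
*When $L=0$ this holds for all $W\in\overline H^{1/2}(\Omega_\mp)$, without the last term.*

*Proof.* By symmetry it suffices to treat $U=T_c^-W$. Normalize so that $|c|_k=1$ and $\|W\|_{1/2}+L\|W^*\|=1$.

*Step 1: a square function estimate.* Off the diagonal, $c(D)$ has a kernel $K(x-y)$, where $K$ is even, homogeneous of degree $-n$, and has mean zero on the sphere. If $E$ is a half-space and $x\notin\overline E$, then
$$\int_E\nabla^jK(x-y)\,dy=0,\qquad j=1,2. \tag{2.4}$$
Indeed, for $j=1$ the divergence theorem leads to $\int_{\partial E}K(x-y)\,d\sigma(y)$. This is a multiple of the integral of $K$ over a hemisphere, which vanishes. Differentiation in $x$ gives the case $j=2$.

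Introduce
$$\Phi(z,r)=(z,\psi^r(z)-2Mr),\qquad J=2M-\partial_r\psi^r\in[M,3M].$$
The map $\Phi$ is a bi-Lipschitz diffeomorphism of $\mathbb R^{n-1}\times\mathbb R_+$ onto $\Omega_-$, with $Mr\le|\delta(\Phi)|\le3Mr$. Take
$$x=\Phi(z,r),\qquad E=\{y_n>\psi^r(z)+(y'-z)\cdot\nabla\psi^r(z)\}.$$
For $y\in E\cup\Omega_+$, $|x-y|$ is comparable to $r+|y-z_\Sigma|$. By (2.4), in the integral for $\nabla^jU(x)$ we can replace $W$ by
$$(W-W_{z,r})1_{\Omega_+}+W_{z,r}(1_{\Omega_+}-1_E).$$
Summing over dyadic annuli for the first term, we obtain for $j=1,2$:
$$r^j|\nabla^jU(\Phi(z,r))|\lesssim\alpha(z,r):=\sum_{l\ge0}2^{-l}\omega_W(z,2^lr)+\beta(z,r)|W_{z,r}|. \tag{2.5}$$
By (2.1) and Lemma 2.2, $\|\alpha\|_{\mathcal T}\lesssim1$. Since $\|U\|\lesssim1$, (A.1) gives $\|U\|_{1/2}\lesssim1$.

*Step 2: a differential equation.* Let $b\in\mathbb R^{n-1}$, $|b|\le M$. Since $c$ is even, it equals $c(-b,1)$ on the whole punctured line $\xi'+b\xi_n=0$. Taylor's formula near this line, and division away from it, give
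$$\xi_n\big(c(\xi)-c(-b,1)\big)=\sum_{j<n}(\xi_j+b_j\xi_n)\,c_j(\xi;b).$$
Here the $c_j$ are smooth, even and homogeneous of degree $0$, with $|c_j|_{k-2}+|\nabla_bc_j|_{k-2}\lesssim1$. As $W$ vanishes in $\Omega_-$,
$$\partial_nU=\sum_{j<n}(\partial_j+b_j\partial_n)\,c_j(D;b)W\quad\text{in }\Omega_-. \tag{2.6}$$
The estimate (2.5) also holds with $c_j$ or $\nabla_bc_j$ in place of $c$.

Set
$$v=(U+rJ\,\partial_nU)(\Phi),\qquad G_j=-rJ^2\,\big(\partial_nc_j(D;b)W\big)(\Phi)\big|_{b=\nabla\psi^r(z)}.$$
Since $\partial_r\Phi=(0,-J)$,
$$\partial_rv=r(\partial_rJ)\,\partial_nU(\Phi)-rJ^2\,\partial_n^2U(\Phi).$$
On functions composed with $\Phi$, $\partial_{z_j}$ acts as $\partial_j+b_j\partial_n$ with $b=\nabla\psi^r(z)$. By (2.6), the last term above is therefore $\operatorname{div}_zG$, up to terms where a derivative falls on $J$ or $b$. Using (2.2) and (2.5), we find
$$\partial_rv=\operatorname{div}_zG+r^{-1}R,\qquad|G|+r|\nabla_zv|\lesssim\alpha,\qquad|R|\lesssim\alpha\beta. \tag{2.7}$$

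*Step 3: convergence.* Let $\tilde v(\cdot,r)=\varphi_r*v(\cdot,r)$. Since $\int_1^2\|v(\cdot,r)\|^2dr\lesssim1$, there is an $r_0\in[1,2]$ with $\|\tilde v(\cdot,r_0)\|\lesssim1$. By (2.7),
$$r\partial_r\tilde v=\sum_j(\partial_j\varphi)_r*G_j-\sum_j(z_j\varphi)_r*(r\partial_jv)+\varphi_r*R. \tag{2.8}$$
We claim that the integral $\int_\rho^{r_0}\cdots\,dr/r$ of each term converges a.e. as $\rho\to0$, and that its supremum over $\rho$ has $L_2$-norm $\lesssim1$.

For the last term, let $0\le f\in L_2$. Lemma 2.2 gives
$$\iint(\varphi_r*|R|)\,f\,\frac{dz\,dr}r\lesssim\|\alpha\|_{\mathcal T}\,\|\beta\,(\varphi_r*f)\|_{\mathcal T}\lesssim\|f\|.$$
So this term is absolutely integrable in $r$, with the asserted bound.

The other integrals have the form $I_\rho=\int_\rho^{r_0}\phi_r*F(\cdot,r)\,dr/r$, where $\phi\in C_0^\infty$ has integral $0$ and $\|F\|_{\mathcal T}\lesssim1$. By Plancherel's theorem and the Cauchy–Schwarz inequality, $I_0$ exists in $L_2$ and $\|I_0\|\lesssim1$. The difference $\Delta_\rho=I_\rho-\varphi_\rho*I_0$ satisfies
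$$|\hat\Delta_\rho(\zeta)|\lesssim\int_0^{r_0}\min\{\rho/r,\,r/\rho\}\,|\hat F(\zeta,r)|\,\frac{dr}r .$$
Hence $\Delta$ has $\mathcal T$-norm $\lesssim1$ on $\rho<r_0$. So has
$$\rho\partial_\rho\Delta=-\phi_\rho*F-(\rho\partial_\rho\varphi_\rho)*I_0.$$
Sobolev's inequality in the variable $\log\rho$ shows that $\|\sup_\rho|\Delta_\rho|\|\lesssim1$ and that $\Delta_\rho\to0$ a.e. The maximal theorem handles $\varphi_\rho*I_0$. This proves the claim.

Thus $\frac2r\int_{r/2}^r\tilde v(z,\rho)\,d\rho$ converges a.e., and its maximal function has norm $\lesssim1$. It is an average of $U$ as in Lemma 2.1 $1^\circ$, plus an error whose square is $\lesssim\int_{r/2}^r\varphi_\rho*\alpha^2\,d\rho/\rho$. The error tends to $0$ a.e., and its supremum has norm $\lesssim1$. Lemma 2.1 $1^\circ$ completes the proof. ∎

For an $x$-dependent symbol of degree $0$, let
$$[c]=m_0+(m_0m_1)^{1/2},\qquad m_j=\sup_x|\nabla_x^jc(x,\cdot)|_{k'},$$
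with $k'$ as in (A.2). By (A.2), Lemma 2.1 $3^\circ$ and Theorem 2.3, we have for even $c$:
$$\|T_c^\pm\|_{L_2\to L_2}+\|T_c^\pm\|_{\mathcal X_\mp\to\mathcal X_\pm}\lesssim[c]. \tag{2.9}$$

For $C^1$-domains we also need a comparison with the flat case. The map $x\mapsto(x',\delta(x))$ identifies the spaces $L_2$, $\overline H^{1/2}$ and $\mathcal X_\pm$ with those for $\psi=0$, with uniformly equivalent norms. Let $T_c^{\pm,0}$ denote the operators for $\psi=0$.

**Lemma 2.4.** *Let $M=1$, $L\le\frac12$, and let $c$ be as in Theorem 2.3. Then*
$$\|(T_c^\pm-T_c^{\pm,0})W\|\lesssim L|c|_k\|W\|,\qquad\|(T_c^\pm-T_c^{\pm,0})W\|_{1/2}\lesssim L|c|_k\|W\|_{\mathcal X}.$$

*Proof.* Let $|c|_k=1$. In flat coordinates, the kernel of $T_c^--T_c^{-,0}$ from $(y',t)$ to $(z,-r)$ is
$$K_1=K(z-y',\psi(z)-\psi(y')-r-t)-K(z-y',-r-t).$$
With $\ell=|z-y'|+r+t$, we have $|K_1|\lesssim L\ell^{-n}$ and $|\nabla_{z,r}K_1|\lesssim L\ell^{-n-1}$. The first estimate follows from Young's inequality in $z$ and Hilbert's inequality for the kernel $(r+t)^{-1}$.

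The point $(z,\psi(z)-r)$ lies at least $r/2$ below the half-space $E$ of Step 1. Hence (2.4) gives $|\iint\nabla_{z,r}K_1\,dy'dt|\lesssim\beta/r$. Writing $W=(W-W_{z,r})+W_{z,r}$, we get
$$r\,\big|\nabla(T_c^--T_c^{-,0})W(z,-r)\big|\lesssim L\sum_{l\ge0}2^{-l}\omega_W(z,2^lr)+\beta|W_{z,r}|.$$
Now use (2.1), Lemma 2.2 and (A.1). ∎

### 2.4 Order-reducing operators

Choose $\chi_0\ge0$ in $C_0^\infty(\{|\theta'|<\frac1{5M}\})$ with integral $1$, and write $\theta=(\theta',1)$. On the tube where $\operatorname{Im}(\theta\cdot\zeta)<0$ for all $|\theta'|\le\frac1{5M}$, define
$$\mu(\zeta)=\int(i\theta\cdot\zeta)^{-1/2}\chi_0(\theta')\,d\theta',\qquad\lambda^t=\mu^{-2t},\quad t\in\mathbb R.$$
The powers are holomorphic, since $\operatorname{Re}\mu(\zeta)\gtrsim|\zeta|^{-1/2}$.

The function $\mu$ is the Fourier–Laplace transform of $\pi^{-1/2}x_n^{1/2-n}\chi_0(x'/x_n)1_{x_n>0}$, which is homogeneous and smooth outside $0$. Hence $\mu$ has a smooth boundary value $\mu(\xi)$ on $\mathbb R^n\setminus0$. Moreover, $\mu(\xi',\xi_n-i)$ is a classical elliptic symbol with principal part $\mu(\xi)$. Set
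$$\Lambda_+^t=\operatorname{Op}\big(\lambda^t(\xi',\xi_n-i)\big),\qquad\Lambda_-^t=(\Lambda_+^t)^*.$$
These are classical $\psi$do's of order $t$, with inverses $\Lambda_\pm^{-t}$.

The symbol of $\Lambda_+^t$ is holomorphic and polynomially bounded in the tube. By the Paley–Wiener–Schwartz theorem its kernel is supported in $\mathcal C_{5M}$. Thus *$\Lambda_\pm^t$ preserves support in $\overline\Omega_\pm$*. The definition also gives
$$\lambda(-\xi)=\overline{\lambda(\xi)},\qquad\lambda(\xi)=\pm i|\lambda(\xi)|\ \text{ when }|\xi'|<\pm5M\xi_n. \tag{2.10}$$

**Lemma 2.5.** *Let $W\in L_2(\Omega_+)$, $u=\Lambda_+^{-a}W$ and $d=\operatorname{dist}(\cdot,\Sigma)$. Then $(d^{-a}u)^*\lesssim W^*$. At every point where $\psi$ is differentiable and $\gamma_0W$ exists,*
$$\gamma_0(d^{-a}u)=\Gamma(a+1)^{-1}|\lambda(\nu)|^{-a}\,\gamma_0W. \tag{2.11}$$

*Proof.* By the homogeneity of $\lambda$, the kernel of $\Lambda_+^{-a}$ is $e^{-x_n}k_a(x)$, where $k_a$ is homogeneous of degree $a-n$, smooth outside $0$ and supported in $\mathcal C_{5M}$.

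When $x-y\in\mathcal C_{5M}$, $|x-y|$ is comparable to $\delta(x)-\delta(y)$. So $u(x)$ depends only on $W$ in $B(x,C\delta(x))$. Schur's test with the weight $\delta^{-1/2}$ applies to the kernel $\delta(x)^{-a}|k_a(x-y)|$, because
$$t^{-a}\int_0^t(t-s)^{a-1}s^{-1/2}ds=Ct^{-1/2},\qquad\int_s^\infty t^{-a-1/2}(t-s)^{a-1}dt=C's^{-1/2}.$$
It follows that
$$\|d^{-a}u\|_{L_2(B_+(z,r))}\lesssim\|W\|_{L_2(B_+(z,Cr))}.$$
This proves the maximal estimate. Applied to $W-(\gamma_0W)(z_\Sigma)1_{\Omega_+}$, it reduces (2.11) to the case $W=1_{\Omega_+}$.

In that case $d^{-a}u$ is bounded, so it suffices to find its nontangential limit. By rescaling and dominated convergence, the limit is $A=\int_{y\cdot\nu<1}k_a\,dy$. Homogeneity gives $\int_{y\cdot\nu<s}k_a\,dy=As^a$, and hence
$$\Gamma(a+1)A=\int e^{-y\cdot\nu}k_a(y)\,dy=\lambda^{-a}(-i\nu)=|\lambda(\nu)|^{-a}.\qquad∎$$

## 3. Integration by parts above a Lipschitz graph

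Let $Q$ have order $0$ and an even principal symbol $q$, with $q^{-1}$ bounded. We study the equation
$$QW=g+Z,\qquad W\in L_2(\Omega_+),\quad Z\in L_2(\Omega_-),\quad g\in H^s(\mathbb R^n), \tag{3.1}$$
where $0<s\le1$. Changing $Q$ by an operator of order $-1$ only changes $g$.

The first part of the next lemma is Savaré's argument. The second part reaches the exponent $\frac12$, which in general fails for $W$ itself.

**Lemma 3.1.** *Let $q$ be Hermitian positive definite, let $A=\operatorname{Op}(q^{1/2})$, and assume (3.1).*

*$1^\circ$ $W\in H^t(\mathbb R^n)$ for all $t<\min\{s,\frac12\}$.*

*$2^\circ$ If $s>\frac12$, then $\Pi AW\in H^{1/2}(\mathbb R^n)$.*

*Proof.* We can take $Q=A^*A$. Let $V=AW$ and
$$\phi(y)=\|V-\tau_yV\|^2=2(2\pi)^{-n}\int(1-\cos y\cdot\xi)\,|\hat V|^2\,d\xi.$$
The operator $A_y=\tau_yA\tau_{-y}$ depends smoothly on $y$ in the $L_2$ operator norm. For $y\in\mathcal C_M$, the function $W-\tau_yW$ vanishes in $\Omega_-$, so it is orthogonal to $Z$. Since $\phi(y)=2\operatorname{Re}\langle V,V-\tau_yV\rangle$, we get
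$$\phi(y)=2\operatorname{Re}\langle g,W-\tau_yW\rangle+2\operatorname{Re}\langle V,(A-A_y)\tau_yW\rangle,\qquad y\in\mathcal C_M. \tag{3.2}$$

$1^\circ$. Suppose $W\in H^t$ with $t\ge0$, and let $m=\min\{1,s+t\}$. By (3.2), $\phi(y)=O(|y|^m)$ for small $y\in\mathcal C_M$. Averaging over $\mathcal C_M\cap B(0,h)$ gives
$$\int\min\{1,h|\xi|\}^2\,|\hat V|^2\,d\xi\le Ch^m,\qquad0<h\le1. \tag{3.3}$$
So $V$, and by ellipticity $W$, is in $H^{t'}$ for all $t'<m/2$. Iteration from $t=0$ proves $1^\circ$.

$2^\circ$. Choose $t<\frac12$ with $\kappa=s+t-1>0$; note that $\kappa\le t$. Then (3.3) holds with $m=1$. Taylor expansion in (3.2) gives
$$\phi(y)=l(y)+O(|y|^{1+\kappa}),\qquad y\in\mathcal C_M,$$
with $l$ *linear*. For a unit vector $\vartheta\in\mathbb R^{n-1}$, set $\theta_\pm=(\pm\vartheta/M,1)$ and $\theta_0=(0,1)$. The linear term cancels in the second difference, so
$$\int_\varepsilon^1\big[\phi(h\theta_+)+\phi(h\theta_-)-2\phi(h\theta_0)\big]\frac{dh}{h^2}=O(1)\quad\text{as }\varepsilon\to0. \tag{3.4}$$

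For each of these three vectors $\theta$,
$$\int_\varepsilon^1(1-\cos h\theta\cdot\xi)\frac{dh}{h^2}=\frac\pi2|\theta\cdot\xi|\,1_{|\xi|\le1/\varepsilon}+O\big(1+\varepsilon^{-1}\min\{1,\varepsilon|\xi|\}^2\big).$$
By (3.3), the error has a bounded integral against $|\hat V|^2$. Furthermore,
$$|\theta_+\cdot\xi|+|\theta_-\cdot\xi|-2|\xi_n|=2\big(|\vartheta\cdot\xi'|/M-|\xi_n|\big)_+.$$
Thus (3.4) and monotone convergence give
$$\int\big(|\vartheta\cdot\xi'|/M-|\xi_n|\big)_+|\hat V|^2\,d\xi<\infty.$$
A sum of finitely many such weights dominates a multiple of $|\xi|$ on $\{|\xi'|\ge2M|\xi_n|\}$. ∎

From now on let $s>\frac12$. Restricting (3.1) to $\Omega_-$, and applying $\operatorname{Op}(q^{-1})$ to (3.1), we find from Lemma 2.1 $2^\circ$:
$$Z-T_q^-W\in\mathcal X_-,\qquad W-T_{q^{-1}}^+Z\in\mathcal X_+. \tag{3.5}$$

**Theorem 3.2.** *If $q$ is Hermitian positive definite and (3.1) holds with $s>\frac12$, then $W\in\mathcal X_+$.*

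*Proof.* The operators $\mathcal R_j=(\partial_j\Lambda_+^{-1})^*$, $j=1,\dots,n$, have order $0$ and preserve support in $\overline\Omega_-$. Let $\varrho(\xi)$ be the vector of their principal symbols. By (2.10),
$$\varrho(\xi)=\operatorname{sign}(\xi_n)\,\xi/|\lambda(\xi)|\quad\text{for }|\xi'|<5M|\xi_n|.$$
In this cone $\varrho$ is real and even, and $q^{-1}(x,\xi)=q^{-1}(x,\varrho(\xi))$.

Let $\chi(\xi)$ be smooth, even and homogeneous of degree $0$, equal to $1$ for $|\xi'|\le2M|\xi_n|$ and to $0$ for $|\xi'|\ge4M|\xi_n|$. Truncate the expansion (A.2) of $q^{-1}$. Approximate the finitely many remaining $Y_l$ by polynomials, in $C^{k'}$ near the compact set $\varrho(\operatorname{supp}\chi\setminus0)\subset\mathbb R^n\setminus0$. This gives a finite sum $m=\sum_\alpha b_\alpha(x)\varrho(\xi)^\alpha$ such that, in the decomposition
$$q^{-1}=m+c+c',\qquad c=\chi(q^{-1}-m),\quad c'=(1-\chi)(q^{-1}-m),$$
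the symbol $c$ is even and $[c]$ is as small as we wish. By (2.9) we can arrange that $T_c^+T_q^-$ has norm $\le\frac12$ both in $L_2(\Omega_+)$ and in $\mathcal X_+$.

The operator $\operatorname{Op}(m)$ differs from $\sum b_\alpha\mathcal R^\alpha$ by an operator of order $-1$, and $r^+\mathcal R^\alpha Z=0$. Hence $T_m^+Z\in\overline H^1(\Omega_+)\subset\mathcal X_+$.

Next, $Z\equiv A^*AW$ modulo $H^s$, and $c'$ vanishes for $|\xi'|\le2M|\xi_n|$. Therefore
$$\operatorname{Op}(c')Z\equiv\operatorname{Op}(c'q^{1/2})\,\Pi AW\quad\text{modulo }H^s.$$
Expand $c'q^{1/2}$ by (A.2). Lemma 3.1 $2^\circ$ and Lemma 2.1 $2^\circ$–$4^\circ$ then show that $T_{c'}^+Z\in\mathcal X_+$.

Now (3.5) gives $(I-T_c^+T_q^-)W\in\mathcal X_+$. The Neumann series for the inverse converges in both spaces, so $W\in\mathcal X_+$. ∎

For non-Hermitian symbols we perturb from the half-space.

**Theorem 3.3.** *Let $M=1$. Let $q_0(\xi)$ be even and homogeneous of degree $0$, and assume that $q_0+q_0^*>0$, or that $q_0$ is scalar and avoids a closed ray from $0$. There is an $\varepsilon>0$, depending on $q_0$, with the following property. If*
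$$L+[q-q_0]+[q^{-1}-q_0^{-1}]\le\varepsilon$$
*and (3.1) holds with $s>\frac12$, then $W\in\mathcal X_+$.*

*Proof.* We use flat coordinates. Set
$$\mathcal K=T_{q^{-1}}^+T_q^-,\qquad\mathcal K_0=T_{q_0^{-1}}^{+,0}T_{q_0}^{-,0}.$$
By (3.5), $(I-\mathcal K)W\in\mathcal X_+$. By (2.3), (2.9) and Lemma 2.4,
$$
\begin{aligned}
\|(\mathcal K-\mathcal K_0)Y\|&\le C\varepsilon\|Y\|,&\qquad\|(\mathcal K-\mathcal K_0)Y\|_{1/2}&\le C\varepsilon\|Y\|_{\mathcal X},\\
\|\mathcal K_0Y\|_{\mathcal X}&\le C\|Y\|_{1/2},&\|\mathcal KY\|_{\mathcal X}&\le C\|Y\|_{1/2}+C\varepsilon\|Y\|_{\mathcal X}.
\end{aligned}\tag{3.6}
$$

On the half-space,
$$I-\mathcal K_0=\big(r^+q_0^{-1}(D)e^+\big)\big(r^+q_0(D)e^+\big).$$
Both factors are invertible in $L_2$. In the strongly elliptic case this is the Lax–Milgram lemma. In the scalar case, $q_0^{\pm1}(\xi',\cdot)$ is for $\xi'\ne0$ continuous and nonzero on $\mathbb R\cup\{\infty\}$, with winding number $0$. Its Wiener–Hopf operator on $L_2(\mathbb R_+)$ is therefore invertible [GF74]. The inverses are uniformly bounded, by homogeneity and compactness of $\{|\xi'|=1\}$.

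An even symbol $c(\xi)$ of degree $0$ satisfies $|c(\xi)-c(0,1)|\le C|\xi'|/|\xi|$, and constants do not contribute to $T_c^{\pm,0}$. Hence $\|\mathcal K_0Y\|_{1/2}\le C\|\langle D'\rangle^{1/2}Y\|$. Also, $\mathcal K_0$ commutes with $\langle D'\rangle^{1/2}$. The identity
$$(I-\mathcal K_0)^{-1}=I+\mathcal K_0(I-\mathcal K_0)^{-1}$$
now shows that $(I-\mathcal K_0)^{-1}$ is bounded in $\overline H^{1/2}$. By (3.6) it is then bounded in $\mathcal X_+$.

Let $\mathcal B=(I-\mathcal K_0)^{-1}(\mathcal K-\mathcal K_0)$, so that $(I-\mathcal B)W\in\mathcal X_+$. The norm of $\mathcal B$ in $L_2$ is $O(\varepsilon)$, and
$$\|\mathcal BY\|_{1/2}\le C\varepsilon\|Y\|_{\mathcal X},\qquad\|\mathcal BY\|_{\mathcal X}\le C\|Y\|_{1/2}+C\varepsilon\|Y\|_{\mathcal X}.$$
Thus $\mathcal B^2$ has norm $O(\varepsilon)$ in $\mathcal X_+$. For small $\varepsilon$ the Neumann series converges in both spaces. ∎

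The boundary term comes from the following limit.

**Lemma 3.4.** *Let $W,W'\in\mathcal X_+$, and let $\theta$ be a unit vector in the interior of $\mathcal C_M$. Then*
$$\lim_{h\to0+}h^{-1}\big\langle Q(W-\tau_{h\theta}W),\,W'-\tau_{h\theta}W'\big\rangle=\int_\Sigma(\theta\cdot\nu)\,\big(q(x,\nu)\gamma_0W,\gamma_0W'\big)\,d\sigma.$$

*Proof.* The surface $\Sigma$ is also a Lipschitz graph in the direction $\theta$, and the space $\mathcal X_+$ does not depend on the direction. So we can rotate to have $\theta=(0,1)$. Then $(\theta\cdot\nu)\,d\sigma=dz$.

Let $w(z)=\gamma_0W(z_\Sigma)$, and let $S_hw=h^{-1/2}w(x')1_{0<\delta<h}$; the map $S_h$ is an isometry. We first show that
$$h^{-1/2}(W-\tau_{h\theta}W)-S_hw\to0\quad\text{in }L_2(\mathbb R^n). \tag{3.7}$$
On $\{\delta>h\}$ this holds because an extension $F\in H^{1/2}(\mathbb R^n)$ of $W|_{\Omega_+}$ satisfies $\|F-\tau_{h\theta}F\|^2=o(h)$. On $\{0<\delta<h\}$ the squared norm is at most a constant times
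$$\int\operatorname{avg}_{B_+(z,Ch)}|W-w(z)|^2\,dz+\sup_{|y|\le h}\|w-w(\cdot-y)\|^2.$$
This tends to $0$ by dominated convergence, since $W^*\in L_2$.

The functions $h^{-1/2}(W-\tau_{h\theta}W)$ tend to $0$ in $H^{-1}$, so we can replace $Q$ by $\operatorname{Op}(q)$. By (A.2) we can assume $q=b(x)c(\xi)$ with $c$ scalar and even. On the strip, $b(x)$ can be replaced by its value on $\Sigma$. By (3.7) and polarization, it remains to show that for $w\in L_2(\mathbb R^{n-1})$,
$$\langle c(D)S_hw,S_hw\rangle\to\int c(-\nabla\psi,1)\,|w|^2\,dz. \tag{3.8}$$

Take the Fourier transform in $x_n$. Since $c$ is even, the left-hand side equals
$$\frac1{2\pi}\int|\hat1_{[0,1]}(t)|^2\,\big\langle c(D'/\xi_n,1)\,e^{-i\xi_n\psi}w,\;e^{-i\xi_n\psi}w\big\rangle\Big|_{\xi_n=t/h}\,dt.$$
For each $y\in\mathbb R^{n-1}$, Rademacher's theorem gives, in $L_2$ as $|\xi_n|\to\infty$,
$$e^{i\xi_n\psi}e^{iy\cdot D'/\xi_n}e^{-i\xi_n\psi}w=e^{-i\xi_n(\psi(\cdot+y/\xi_n)-\psi)}\,w(\cdot+y/\xi_n)\to e^{-iy\cdot\nabla\psi}w.$$
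By Lévy's continuity theorem, the spectral measure of $D'/\xi_n$ at $e^{-i\xi_n\psi}w$ converges weakly to the image of $|w|^2dz$ under $-\nabla\psi$. The function $c(\cdot,1)$ is bounded and continuous, so (3.8) follows by dominated convergence in $t$. ∎

For $\theta\in\mathbb R^n$, write $\partial_\theta=\theta\cdot\nabla$ and
$$I_\theta(u,u')=\langle r^+Pu,\partial_\theta u'\rangle+\langle\partial_\theta u,r^+P^*u'\rangle-\langle[P,\partial_\theta]u,u'\rangle.$$

**Theorem 3.5.** *Let $P=\operatorname{Op}(\eta p_0)$, with $p_0$ even of degree $2a$. Assume that $q=|\lambda|^{-2a}p_0$ and $q^*$ satisfy the hypotheses of Theorem 3.2 or Theorem 3.3. Let $u,u'\in\dot H^a(\overline\Omega_+)$ with $r^+Pu,\ r^+P^*u'\in\overline H^{s-a}(\Omega_+)$, $\frac12<s\le1$.*

*Then $u,u'\in H^{a+t}$ for all $t<\frac12$. The functions $d^{-a}u$ and $d^{-a}u'$ have maximal functions in $L_2$ and boundary values a.e., and*
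$$I_\theta(u,u')=\Gamma(a+1)^2\int_\Sigma(\theta\cdot\nu)\big(s_0\gamma_0(d^{-a}u),\gamma_0(d^{-a}u')\big)\,d\sigma. \tag{3.9}$$

*Proof.* Set $Q=\Lambda_-^{-a}P\Lambda_+^{-a}$, $W=\Lambda_+^au$ and $W'=\Lambda_+^au'$. The principal symbol of $Q$ is $q$, which is even by (2.10). Let $f,f'\in H^{s-a}(\mathbb R^n)$ extend $r^+Pu$ and $r^+P^*u'$.

By the support properties of $\Lambda_\pm^t$, (3.1) holds with $g=\Lambda_-^{-a}f$ and $Z=\Lambda_-^{-a}(Pu-f)$. So $W\in\mathcal X_+$, and likewise $W'\in\mathcal X_+$. In particular $W,W'\in H^t(\mathbb R^n)$ for $t<\frac12$. Together with Lemma 2.5, this proves the first assertions.

Both sides of (3.9) are linear in $\theta$, so we can take $\theta$ as in Lemma 3.4. Let $\tau=\tau_{h\theta}$. Since $u-\tau u$ and $u'-\tau u'$ lie in $\dot H^a(\overline\Omega_+)$,
$$\langle P(u-\tau u),u'-\tau u'\rangle=\langle f,u'-\tau u'\rangle+\langle u-\tau u,f'\rangle+\langle(\tau^{-1}P\tau-P)u,u'\rangle.$$
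Divide by $h$ and let $h\to0$. The right-hand side tends to $I_\theta(u,u')$, since $u,u'\in H^{a+1-s}$. The left-hand side is $h^{-1}\langle Q(W-\tau W),W'-\tau W'\rangle$. Lemma 3.4 and (2.11) give (3.9). ∎

## 4. Integration by parts over bounded Lipschitz domains

Now $r^+$ denotes restriction to $\Omega$. Define
$$\mathcal D(P)=\{u\in\dot H^a(\overline\Omega):\ r^+Pu\in\overline H^{s-a}(\Omega)\text{ for some }s>\tfrac12\}.$$

**Theorem 4.1.** *Let $P$ have order $2a>0$ and even principal symbol, and assume (H1) or (H2). Let $u\in\mathcal D(P)$. Then $u\in\dot H^{a+t}(\overline\Omega)$ for all $t<\frac12$, the function*
$$y\mapsto\sup_{0<r\le1}\big(\operatorname{avg}_{B(y,r)\cap\Omega}|d^{-a}u|^2\big)^{1/2}$$
*is in $L_2(\partial\Omega)$, and $\gamma_0(d^{-a}u)$ exists a.e. The same holds for $u'\in\mathcal D(P^*)$, and (1.2) is valid for $j=1,\dots,n$.*

*Proof.* We can take a common $s\in\,]\frac12,1]$ for $u$ and $u'$. An operator of order $2a-1$ maps $H^a$ into $H^{1-a}$. It therefore does not affect $\mathcal D(P)$, and its contribution to $I_\theta$ vanishes by integration by parts on $\mathbb R^n$. So let $P=\operatorname{Op}(\eta p_0)$. For $\chi\in C_0^\infty$, the commutator $[P,\chi]$ has order $2a-1$. Hence $\chi u$ and $\chi u'$ satisfy the same hypotheses as $u$ and $u'$.

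Let $x_0\in\partial\Omega$. After a rotation, $\Omega$ coincides in $B(x_0,2\rho)$ with a set $\Omega_+$ as in Section 2. Replace $p_0$ by
$$\tilde p_0(x,\xi)=p_0\big(x_0+\chi_1((x-x_0)/\rho)(x-x_0),\,\xi\big),$$
where $\chi_1\in C_0^\infty(B(0,2))$ takes values in $[0,1]$ and equals $1$ on $B(0,1)$. For small $\rho$, Theorem 3.5 applies to $\tilde P=\operatorname{Op}(\eta\tilde p_0)$. This is clear under (H1). Under (H2), take $\nu(x_0)=(0,1)$, $M=1$ and $q_0=|\lambda|^{-2a}p_0(x_0,\cdot)$. Then $L$ can be taken to tend to $0$ with $\rho$, and $[q^{\pm1}-q_0^{\pm1}]=O(\rho^{1/2})$.

Suppose that $u,u'$ are supported in $B(x_0,\rho/2)$. By pseudolocality they satisfy the hypotheses of Theorem 3.5 for $\tilde P$ and $\Omega_+$. The replacement changes neither side of (1.2), so all assertions hold for such functions.

Finitely many of the balls $B(x_0,\rho/2)$ cover $\overline\Omega$ together with $\Omega$. Choose a smooth partition of unity $\{\chi^{(i)}\}$ on $\overline\Omega$ so fine that any two intersecting supports lie in a common set of this cover. The pieces of $u,u'$ supported in $\Omega$ are in $H^{a+s}$, by interior elliptic regularity. This gives the assertions on regularity and boundary values.

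It remains to check (1.2) for each pair $\chi^{(i)}u$, $\chi^{(l)}u'$. Pairs supported in one of the balls were treated above. For the other pairs, the supports are disjoint or both lie in $\Omega$, so the boundary term is zero. Integration by parts on $\mathbb R^n$ is then justified, by pseudolocality or by the $H^{a+s}$-regularity, and gives $I_\theta=0$. ∎

As in [G16, Th. 4.7], the formula extends to variable vector fields.

**Theorem 4.2.** *Let $P,\Omega,u,u'$ be as in Theorem 4.1, and let $X=\sum X_j\partial_j$ be a smooth real vector field. Then*
$$
\begin{aligned}
\langle r^+Pu,Xu'\rangle+\langle Xu,r^+P^*u'\rangle={}&\Gamma(a+1)^2\int_{\partial\Omega}(X\cdot\nu)\big(s_0\gamma_0(d^{-a}u),\gamma_0(d^{-a}u')\big)\,d\sigma\\
&-\langle(\operatorname{div}X)Pu,u'\rangle+\langle[P,X]u,u'\rangle.
\end{aligned}\tag{4.1}
$$

*Proof.* We can assume $X_j\in C_0^\infty$. Apply (1.2) to $X_ju$ and $u'$, and sum over $j$. Then use
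$$\langle r^+PX_ju,\partial_ju'\rangle=\langle r^+Pu,X_j\partial_ju'\rangle-\langle\partial_j[P,X_j]u,u'\rangle$$
together with
$$\sum_j\big(\partial_j[P,X_j]+[P,\partial_j]X_j\big)=[P,X]+[P,\operatorname{div}X].\qquad∎$$

**Corollary 4.3.** *Let $N=1$ and $P=P^*$, and assume (H1). Let $u\in\dot H^a(\overline\Omega)$ be a real solution of $r^+Pu=f(u)$. Here $f$ is real and Lipschitz, or $f$ is real and locally Lipschitz and $u$ is bounded. Then $u\in\mathcal D(P)$, and with $F(t)=\int_0^tf$,*
$$
\begin{aligned}
-2n\int_\Omega F(u)\,dx+n\int_\Omega f(u)u\,dx={}&\Gamma(a+1)^2\int_{\partial\Omega}(x\cdot\nu)\,s_0\,\gamma_0(d^{-a}u)^2\,d\sigma\\
&+\langle[P,x\cdot\nabla]u,u\rangle.
\end{aligned}\tag{4.2}
$$

*Proof.* We can assume that $f$ is Lipschitz. If $u\in H^{a+t}$ with $0\le t<\frac12$, then $f(u)\in\overline H^t(\Omega)$. The localization and reduction above lead to (3.1) with $s=\min\{1,t+a\}$. By Lemma 3.1 $1^\circ$ and interior regularity, $u\in H^{a+t'}$ for all $t'<\min\{t+a,\frac12\}$. After finitely many steps $t+a>\frac12$, so $u\in\mathcal D(P)$.

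Fix $m\in\,]\frac12,1[$ with $u\in\dot H^m(\overline\Omega)$, and let real $u_k\in C_0^\infty(\Omega)$ converge to $u$ in $H^m$. The functions $f(u_k)$ are bounded in $\overline H^m(\Omega)$ and converge in $L_2(\Omega)$. Hence they converge to $f(u)$ in $\overline H^{1-m}(\Omega)$. We can therefore pass to the limit in
$$\int_\Omega f(u_k)\,x\cdot\nabla u_k\,dx=-n\int_\Omega F(u_k)\,dx.$$
Insert the result in (4.1) with $X=x\cdot\nabla$. ∎

**Example 4.4.** For $P=(-\Delta)^a$ we have $s_0=1$ and $[P,x\cdot\nabla]=2aP$. So for every $a>0$ and every bounded Lipschitz domain,
$$(n-2a)\int_\Omega f(u)u\,dx-2n\int_\Omega F(u)\,dx=\Gamma(a+1)^2\int_{\partial\Omega}(x\cdot\nu)\,\gamma_0(d^{-a}u)^2\,d\sigma.$$
For a Dirichlet eigenfunction with eigenvalue $E>0$, the left-hand side is $-2aE\|u\|^2$. Hence $\gamma_0(d^{-a}u)$ cannot vanish almost everywhere.

Finally we show that "Hermitian" cannot be dropped in (H1), and that "$C^1$" cannot be replaced by "Lipschitz" in (H2). The construction uses a spiralling solution of the Beltrami equation, of a kind familiar in quasiconformal theory.

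**Theorem 4.5.** *Let $a>0$ and $\Omega=\,]0,1[^2$. There is a scalar, $x$-independent, strongly elliptic $\psi$do $P$ of order $2a$ with even symbol, and there are $u,u'\in\dot H^a(\overline\Omega)$ with $r^+Pu,\ r^+P^*u'\in\overline H^{1-a}(\Omega)$, such that:*

- *$\gamma_0(d^{-a}u)$ and $\gamma_0(d^{-a}u')$ exist a.e., but are not in $L_2(\partial\Omega)$;*
- *the boundary integrand in (1.2) is not integrable, although the other three terms are finite.*

*Proof.* The open first quadrant $S$ lies above a Lipschitz graph in the direction $(1,1)$. Let $\lambda$ and $\Lambda_\pm^t$ be associated with it as in Section 2.4. Put
$$\kappa=\tanh\pi,\qquad q(\xi)=1-\kappa\,\frac{\xi_1-i\xi_2}{\xi_1+i\xi_2},\qquad P=\operatorname{Op}(\eta|\lambda|^{2a}q).$$
The symbol is even, and $\operatorname{Re}q\ge1-\kappa>0$. With the Cauchy–Riemann operators $\partial,\bar\partial$, we have $q(D)\bar\partial=\bar\partial-\kappa\partial$.

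Let $m=(1-i)/2$ and define
$$F(x)=\begin{cases}(x_1+ie^{-2\pi}x_2)^m&\text{in }S,\text{ with argument in }[0,\pi/2],\\(x_1+ix_2)^m&\text{outside }S,\text{ with argument in }[-3\pi/2,0].\end{cases}$$
The two expressions agree on the positive $x_1$-axis. On the positive $x_2$-axis their quotient is $e^{2\pi(i-1)m}=e^{2\pi i}=1$. So $F\in H^1_{\rm loc}$. Moreover, $\bar\partial F=\kappa\,\partial F$ in $S$, and $\bar\partial F=0$ outside $S$.

Let $\chi\in C_0^\infty(B(0,\frac12))$ equal $1$ near $0$, and set $W=\chi\bar\partial F\in L_2(S)$. Writing $W=\bar\partial(\chi F)-F\bar\partial\chi$, we get
$$q(D)W\equiv\chi(\bar\partial F-\kappa\,\partial F)\quad\text{modulo }H^1,$$
and the right-hand side vanishes in $S$.

Set $u=\chi\Lambda_+^{-a}W\in\dot H^a(\overline\Omega)$. Then $Pu\equiv\chi\Lambda_-^aq(D)W$ modulo $H^{1-a}$. Since $\Lambda_-^a$ preserves support in the complement of $S$, we have $r^+Pu\in\overline H^{1-a}(\Omega)$. Take $u'=\bar u$; by evenness, $P^*u'=\overline{Pu}$. The three dualities in (1.2) are finite, because $\partial_ju,\partial_ju'\in\dot H^{a-1}(\overline\Omega)$.

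On each edge near $0$, $|\gamma_0W|$ is a positive constant times $|x|^{-1/2}$. By Lemma 2.5 the same is true of $|\gamma_0(d^{-a}u)|=|\gamma_0(d^{-a}u')|$. On the edge $x_j=0$, the boundary integrand in (1.2) therefore has modulus $C|x|^{-1}$ near $0$, with $C>0$. ∎

## Appendix: Spaces and pseudodifferential operators

For a Lipschitz domain $\Omega$, bounded or above a graph, $\dot H^t(\overline\Omega)$ is the subspace of $H^t(\mathbb R^n)$ of elements supported in $\overline\Omega$, and $\overline H^t(\Omega)=r^+H^t(\mathbb R^n)$. We use the following facts, cf. [M00, Ch. 3]:

- $C_0^\infty(\Omega)$ is dense in $\dot H^t(\overline\Omega)$.
- $\overline H^t(\Omega)$ and $\dot H^{-t}(\overline\Omega)$ are dual spaces. All sesquilinear dualities extending the $L_2$ scalar product are written $\langle\cdot,\cdot\rangle$.
- For $0<t<1$, the space $\overline H^t(\Omega)$ is normed by the Gagliardo double integral together with the $L_2$-norm.
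- For $0\le t<\frac12$, $e^+\overline H^t(\Omega)=\dot H^t(\overline\Omega)$.

For $U\in H^1_{\rm loc}(\Omega_\pm)$ one has
$$\|U\|_{1/2}^2\lesssim\|U\|^2+\int_{\Omega_\pm}|\delta|\,|\nabla U|^2\,dx. \tag{A.1}$$
Indeed, the right-hand side bounds the squared norm of $U(x',x_n\pm t)$ in $H^1(\Omega_\pm\times\,]0,1[)$, and $U$ is its trace at $t=0$.

We write $\operatorname{Op}(p)u=(2\pi)^{-n}\int e^{ix\cdot\xi}p(x,\xi)\hat u(\xi)\,d\xi$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The function $\eta(\xi)$ is smooth and radial, equal to $0$ near $0$ and to $1$ for $|\xi|\ge1$. Homogeneous symbols are smooth for $\xi\ne0$, with all derivatives bounded on $\mathbb R^n\times S^{n-1}$.

An operator has *order $m$* if it is continuous from $H^t$ to $H^{t-m}$ for all $t$. It has *principal symbol $p_0$*, homogeneous of degree $m$, if it differs from $\operatorname{Op}(\eta p_0)$ by an operator of order $m-1$. This includes classical $\psi$do's, $(-\Delta)^a$, and $\operatorname{Op}(c)$ for $c$ homogeneous of degree $0$. Principal symbols obey the usual rules for products and adjoints [H85].

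A symbol of degree $0$ has an expansion in spherical harmonics $Y_l$, extended to be homogeneous of degree $0$, cf. [St70, Ch. III]. For each $k$ there is a $k'$ such that
$$c(x,\xi)=\sum_lb_l(x)Y_l(\xi),\qquad\sum_l\|\nabla^jb_l\|_\infty|Y_l|_k\lesssim\sup_x|\nabla_x^jc(x,\cdot)|_{k'}. \tag{A.2}$$
Only even $Y_l$ occur when $c$ is even.

## References

[BN23] J. P. Borthagaray and R. H. Nochetto, *Besov regularity for the Dirichlet integral fractional Laplacian in Lipschitz domains*, J. Funct. Anal. 284 (2023).

[ChT20] A. Chang and X. Tolsa, *Analytic capacity and projections*, J. Eur. Math. Soc. 22 (2020).

[CFR26] R. Colombo, X. Fernández-Real and X. Ros-Oton, *The fractional Laplacian in Lipschitz domains: Dahlberg's Theorem and $L^2$-solvability*, arXiv:2607.14909.

[CT12] V. Cruz and X. Tolsa, *Smoothness of the Beurling transform in Lipschitz domains*, J. Funct. Anal. 262 (2012).

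[DRSV22] S. Dipierro, X. Ros-Oton, J. Serra and E. Valdinoci, *Non-symmetric stable operators: regularity theory and integration by parts*, Adv. Math. 401 (2022).

[DFW21] S. M. Djitte, M. M. Fall and T. Weth, *A generalized fractional Pohozaev identity and applications*, arXiv:2112.10653.

[D85] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985).

[GF74] I. C. Gohberg and I. A. Feldman, *Convolution Equations and Projection Methods for Their Solution*, Amer. Math. Soc., 1974.

[G15] G. Grubb, *Fractional Laplacians on domains, a development of Hörmander's theory of μ-transmission pseudodifferential operators*, Adv. Math. 268 (2015).

[G16] G. Grubb, *Integration by parts and Pohozaev identities for space-dependent fractional-order operators*, J. Differential Equations 261 (2016); arXiv:1511.03901.

[G18] G. Grubb, *Green's formula and a Dirichlet-to-Neumann operator for fractional-order pseudodifferential operators*, Comm. Partial Differential Equations 43 (2018).

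[G22] G. Grubb, *The principal transmission condition*, Math. Eng. 4 (2022).

[H85] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[JK81] D. Jerison and C. Kenig, *The Neumann problem on Lipschitz domains*, Bull. Amer. Math. Soc. 4 (1981).

[KP01] C. Kenig and J. Pipher, *The Dirichlet problem for elliptic equations with drift terms*, Publ. Mat. 45 (2001).

[MY26] W. Ma and S. Yang, *Optimal global Sobolev estimates for fractional Dirichlet problems in bounded Lipschitz domains*, arXiv:2610.05753.

[MOV09] J. Mateu, J. Orobitg and J. Verdera, *Extra cancellation of even Calderón–Zygmund operators and quasiconformal mappings*, J. Math. Pures Appl. 91 (2009).

[M00] W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge Univ. Press, 2000.

[PV95] J. Pipher and G. Verchota, *Dilation invariant estimates and the boundary Gårding inequality for higher order elliptic operators*, Ann. of Math. 142 (1995).

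[RS14] X. Ros-Oton and J. Serra, *The Pohozaev identity for the fractional Laplacian*, Arch. Ration. Mech. Anal. 213 (2014).

[RS15] X. Ros-Oton and J. Serra, *Local integration by parts and Pohozaev identities for higher order fractional Laplacians*, Discrete Contin. Dyn. Syst. 35 (2015).

[RSV17] X. Ros-Oton, J. Serra and E. Valdinoci, *Pohozaev identities for anisotropic integrodifferential operators*, Comm. Partial Differential Equations 42 (2017).

[Sa98] G. Savaré, *Regularity results for elliptic equations in Lipschitz domains*, J. Funct. Anal. 152 (1998).

[St70] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton Univ. Press, 1970.

[St93] E. M. Stein, *Harmonic Analysis*, Princeton Univ. Press, 1993.
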